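\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\JJ}{\mathbb J}
\newcommand{\e}{\varepsilon}
\renewcommand{\a}{\alpha}
\newcommand{\bS}{\bar S}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{\bf Hydrodynamic limits without convexity:\\
the microscopic origin of relaxed junction conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random growth models on a lattice junction made of $N\ge1$ half spaces, in any dimension. The heights are updated at Poisson times by local order preserving rules. Each branch has its own rule, and the rule near the junction may be any other one. No convexity, subadditivity or knowledge of invariant measures is assumed.

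For models whose slopes stay bounded, we prove that the rescaled height converges, at an algebraic rate, to the solution of a deterministic Hamilton-Jacobi equation with a junction condition, and that this condition is relaxed in the sense of Forcadel and Monneau. For one-dimensional branches we prove the converse: whatever the rules on the branches, the junction conditions produced by local defects are dense among all relaxed junction conditions. The results apply to particle systems with a defect or an open boundary and an arbitrary flux. They also give the hydrodynamic limit of Rezakhanlou's growth models with deposition and evaporation in every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Hamilton-Jacobi equations on networks were first studied for convex Hamiltonians, in connection with optimal control and traffic flow \cite{ACCT,IMZ}. In that case every junction condition is equivalent to one described by a single number, the flux limiter \cite{IM}. Without convexity, comparison principles were proved in \cite{LS1,LS2} and then in \cite{FIM2,FIM3}; see \cite{BC} for a general account. The junction conditions that solutions can really satisfy were identified in \cite{Gue,FIM1} for one branch, and by Forcadel and Monneau \cite{FM} for any number of branches. They are called relaxed junction conditions, and they form a much larger family than the flux limiters.

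A junction condition is meant to summarize the large scale effect of a small device, such as a traffic light, a slow bond or a reservoir. This raises two questions. Does a microscopic system with such a device have a macroscopic limit? Which junction conditions arise in this way? Flux limiters have been derived from several microscopic models \cite{GIM,FSZ,FFI,CF}, and Cardaliaguet \cite{Car} characterized them among the semigroups on a junction with two branches. These works all use some form of convexity.

For interacting particle systems, non-convex fluxes are common. On the homogeneous line, the hydrodynamic limit of attractive systems is known for general fluxes \cite{BGRS}. In the presence of a defect, Sepp\"al\"ainen \cite{Sep} treated the totally asymmetric exclusion process with a slow bond, using subadditivity. Bahadoran \cite{Bah1} proved for very general systems that the limit is determined by the maximal current $\phi$ through the defect, provided that the flux truncated at the level $\phi$ has a single hump. He expected this condition to be necessary, and the case of several humps was left open. At an open boundary, general fluxes were treated in \cite{Bah2} for reservoirs adapted to the invariant measures of the bulk. In higher dimension there is a difficulty even without a defect. For growth models with both deposition and evaporation, Rezakhanlou \cite{Rez2} could only show that limit points solve an equation with a possibly random Hamiltonian. Convergence is known when there is a subadditive structure \cite{Rez1}, and for some models with explicit invariant measures \cite{Zha,LT}.

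In this paper we answer both questions for systems with an order preserving height function. We prove the hydrodynamic limit for all such systems with bounded slopes, for any number of branches and in any dimension, with an algebraic rate (Theorem \ref{th:hydro}). The limiting junction condition is relaxed. For one-dimensional branches, we then show that every relaxed junction condition is a uniform limit of conditions produced by local defects, the dynamics on the branches being prescribed (Theorem \ref{th:real}). Hence the class introduced in \cite{FM} is exactly the one needed to describe these systems.

Two ideas in the proof come from earlier work. The first is that independence in time gives concentration through a martingale argument, as in \cite{Kes}, and that concentration makes the mean growth of a plane almost additive in time. It was used for non-convex games and Hamiltonians in \cite{GZ,DSZ}. Some such structure is needed, since non-convex homogenization can fail in static random media \cite{Zil}. This idea yields the Hamiltonians of the branches, but not the junction condition, because a piecewise linear profile does not keep its shape. The second idea is the reduction by Lions and Souganidis \cite{LS2} of the comparison principle to a study of one-dimensional slopes. We give a version of it with polynomial errors (Lemma \ref{lem:wedge}), and we use it to compare the microscopic system \emph{with itself at two different scales}. If the two rescalings differ too much, a piecewise linear profile can be inserted between them. This profile is scale invariant, so we can let it evolve for the same microscopic time in both, and we get a contradiction. The convergence is thus proved before anything is known about the junction condition.

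Order preservation of the heights is essential here. It excludes particles that overtake each other, and junctions where each particle chooses its outgoing branch. We do not expect our rates to be optimal.

\section{Main results}

\subsection{The growth model}

Let $N\ge1$ and $d\ge0$ be integers. Let $J_1,\dots,J_N$ be copies of $[0,+\infty)$ whose origins are identified, and set
$$J=\R^d\times(J_1\cup\dots\cup J_N).$$
A point of $J$ is written $z=(y,x)$, and $x\in J_\a$ is identified with its distance to the origin. We call $\R^d\times J_\a$ a {\bf branch} and $\{x=0\}$ the {\bf junction}. The case $d=0$ is the one of \cite{FM}. For $N=2$ we get $\R^{d+1}$ cut by a hyperplane, and for $N=1$ a half space. We use the distance $|z-z'|=(|y-y'|^2+{\rm dist}(x,x')^2)^{1/2}$, with closed balls $B(z,R)$. The points with integer coordinates are the {\bf sites}, and they form the lattice $\JJ$.

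We fix an integer $r\ge1$ and constants $c_0,\omega\ge1$. An {\bf update} at a site $z$ is a map $U:\R^\JJ\to\R^\JJ$ such that, with $B=B(z,r)\cap\JJ$,
\begin{equation}\label{eq:U}
\left\{\begin{array}{ll}
\mbox{\bf (Locality)}& Uh=h\ \mbox{ outside } B,\\
\mbox{\bf (Monotonicity)}& h\le g\ \mbox{ on }B\quad\Longrightarrow\quad Uh\le Ug\ \mbox{ on }B,\\
\mbox{\bf (Invariance)}& U(h+1)=Uh+1,\\
\mbox{\bf (Bounded steps)}& |Uh-h|\le c_0 .
\end{array}\right.
\end{equation}
Each site $z$ carries a Poisson clock of rate $\omega$. When it rings, the height $h$ is replaced by $Uh$, where $U$ is a random update at $z$ with law $\mu_z$ (and $Uh$ is jointly measurable in $h$ and in the randomness). All clocks and updates are independent. We assume that
\begin{equation}\label{eq:hom}
\left\{\begin{array}{l}
\mbox{the family $(\mu_z)$ is invariant under integer translations of $y$,}\\
\mbox{for $x\in J_\a$ with $x>r$, the law $\mu_z$ is the translate of a fixed law $\mu^\a$.}
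\end{array}\right.
\end{equation}
Since $r$ is arbitrary, this allows any defect of finite thickness. We denote by $S_th$ the height at time $t$ starting from $h$. Given a Lipschitz function $u_0:J\to\R$ and $\e\in(0,1]$, we set
$$h^\e=\e^{-1}u_0(\e\,\cdot),\qquad u^\e(t,z)=\e\,(S_{t/\e}h^\e)(z/\e)\quad\mbox{for }z\in\e\JJ .$$

\begin{Definition}[Confined initial data]
The function $u_0$ is \emph{confined} if the functions $\E S_th^\e$ are Lipschitz continuous on $\JJ$, uniformly in $t\ge0$ and $\e\in(0,1]$.
\end{Definition}

Some condition of this kind is needed to get a continuous limit, as shown by independent deposition with different rates on two branches. It holds automatically in the usual models, for the following reason.

\begin{Remark}[Models with constraints]\label{rem:ext}
Suppose that the updates are only defined on a set $\Gamma=\Gamma+1$ of integer valued, uniformly Lipschitz heights, that they preserve $\Gamma$, and that they satisfy \eqref{eq:U} there. Then the formula
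$$\tilde Uh=\max\big(h-c_0,\ \sup\{Ug:\ g\in\Gamma,\ g\le h\mbox{ on }B\}\big)\quad\mbox{on }B$$
extends them to all real heights, and \eqref{eq:U} still holds. If $\lfloor h^\e\rfloor\in\Gamma$ for all $\e$, then $S_th^\e$ stays within distance $1$ of $S_t\lfloor h^\e\rfloor\in\Gamma$, so $u_0$ is confined.
\end{Remark}

\subsection{The junction problem}

The limit problem is
\begin{equation}\label{eq:HJ}
\left\{\begin{array}{ll}
u_t+H^\a(Du)=0&\mbox{for }t>0,\ x\in J_\a\setminus\{0\},\quad\a=1,\dots,N,\\
u_t+F(Du)=0&\mbox{for }t>0,\ x=0,\\
u(0,\cdot)=u_0&\mbox{on }J.
\end{array}\right.
\end{equation}
At the junction, $Du=(\nabla_yu,\partial_1u,\dots,\partial_Nu)$ belongs to $\R^d\times\R^N$. Solutions are {\bf strong viscosity solutions}, as in \cite{FM}. Test functions are continuous and $C^1$ on each closed branch, and at a contact point with $x=0$ the inequality with $F$ must hold.

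For $p=(p',p^1,\dots,p^N)\in\R^d\times\R^N$, the {\bf wedge} of slope $p$ is
$$W_p(y,x)=p'\cdot y+p^\a x\quad\mbox{for }x\in J_\a .$$
For fixed $p'$, we denote by $G^\a$ the Godunov flux of $H^\a(p',\cdot)$. Thus $G^\a(a,b)$ is the minimum of $H^\a(p',\cdot)$ on $[a,b]$ if $a\le b$, and its maximum on $[b,a]$ if $a\ge b$. It is nondecreasing in $a$ and nonincreasing in $b$.

\begin{Definition}[Relaxed junction condition]
The function $F$ is \emph{relaxed at $p$} if there is $\hat p\in\R^N$ such that
\begin{equation}\label{eq:relaxed}
F(p)=F(p',\hat p)=H^\a(p',\hat p^\a)=G^\a(\hat p^\a,p^\a)\quad\mbox{for all }\a .
\end{equation}
\end{Definition}

In the coercive setting of \cite{FM}, to be relaxed at every $p$ is the Godunov form of the identity $F=\mathfrak RF$, where $\mathfrak R$ is the relaxation operator (see Proposition 3.1, Subsection 4.1 and Theorem 7.2 there). We use this form because the Hamiltonians of particle systems are not coercive.

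\subsection{The hydrodynamic limit}

\begin{Theorem}[Hydrodynamic limit on a junction]\label{th:hydro}
Assume \eqref{eq:U} and \eqref{eq:hom}. There exist deterministic Lipschitz functions $H^\a:\R^{d+1}\to\R$ and $F:\R^{d+N}\to\R$ with the following properties. The function $H^\a$ depends only on the dynamics in the branch $\a$, and $F$ is nonincreasing in $p^1,\dots,p^N$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item For every confined $u_0$, problem \eqref{eq:HJ} has a unique Lipschitz solution $u$.
\item For all $T,R,k\ge1$, there is $C$ such that
\begin{equation}\label{eq:rate}
\Big\|\sup_{t\le T,\ z\in\e\JJ,\ |z|\le R}|u^\e(t,z)-u(t,z)|\Big\|_{L^k}\le C\e^{1/25}.
\end{equation}
\item If $W_p$ is confined, then $t^{-1}S_tW_p(0)\to-F(p)$ almost surely as $t\to\infty$, and $F$ is relaxed at $p$. The vector $\hat p$ consists of the normal slopes at the junction of the solution issued from $W_p$.
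\end{enumerate}
\end{Theorem}

Without a defect, no assumption on the slopes is needed.

\begin{Theorem}[Homogeneous models]\label{th:bulk}
Consider a translation invariant model on $\Z^{d+1}$ satisfying \eqref{eq:U}. There is a deterministic Lipschitz function $H$ such that, for every Lipschitz $u_0$, estimate \eqref{eq:rate} holds with $\e^{1/7}$ in place of $\e^{1/25}$, where $u$ is the viscosity solution of $u_t+H(Du)=0$ with $u(0,\cdot)=u_0$.
\end{Theorem}

\begin{Remark}[Random initial heights]\label{rem:random}
In both theorems, we may start from random heights whose rescalings converge to $u_0$ locally uniformly in probability. The convergence to $u$ is then locally uniform in probability. This follows at once from \eqref{eq:U} and from the finite speed of propagation \eqref{eq:cone} below.
\end{Remark}

\subsection{Which junction conditions occur}\label{ss:which}

We now take $d=0$. We fix integers $a_\a<b_\a$ and set
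$$\Gamma=\{h:\JJ\to\Z:\ a_\a\le h(x+1)-h(x)\le b_\a\mbox{ on }J_\a\mbox{ for all }\a\},\qquad Q=\prod_\a[a_\a,b_\a].$$
We also fix the dynamics on the branches. We assume that the updates drawn from $\mu^\a$ preserve the set of integer heights on $\Z$ with increments in $[a_\a,b_\a]$. A {\bf defect} is any choice of the laws $\mu_z$ in a bounded neighbourhood of the origin, of any finite range, such that $\Gamma$ is preserved and \eqref{eq:U} holds.

By Remark \ref{rem:ext}, initial data with slopes in $Q$ are confined. Their evolution depends only on the restriction of $F$ to $Q$, because a test slope at the junction can be replaced by its projection on $Q$. Let $\mathcal E$ be the set of these restrictions, for all possible defects. Let $\mathcal R$ be the set of functions $F:Q\to\R$ that are nonincreasing in each variable and relaxed at every $p\in Q$, with $\hat p\in Q$.

\begin{Theorem}[Realization of relaxed junction conditions]\label{th:real}
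The closure of $\mathcal E$ for uniform convergence on $Q$ is $\mathcal R$. More precisely, $\mathcal E\subset\mathcal R$, and for every $F\in\mathcal R$ and every integer $\ell\ge r$ there is a defect of range $\ell$ whose junction function $F_\ell$ satisfies
$$\sup_Q|F_\ell-F|\le C\ell^{-0.49}.$$
The constant $C$ depends only on the dynamics on the branches.
\end{Theorem}

\subsection{Examples}

\paragraph{Particle systems with a defect.}
Consider particles on $\Z$, with occupation numbers $n(x)\in\{0,\dots,K\}$. A particle jumps from $x-1$ to $x$ at rate $c_x(n(x-1),n(x))$, and from $x$ to $x-1$ at rate $c'_x(n(x),n(x-1))$. The rates are nondecreasing in the first variable and nonincreasing in the second. They vanish when the first is $0$ or the second is $K$. They are independent of $x$ for large positive $x$ and for large negative $x$, and are otherwise arbitrary.

Define the height by $n(x)=h(x+1)-h(x)$, a jump to the right lowering $h(x)$ by one. Suppose that $h\le g$ and $h(x)=g(x)$. Then $h(x)$ decreases at a rate at least that of $g(x)$, and increases at a rate at most that of $g(x)$. So the usual coupling by uniform marks satisfies \eqref{eq:U}. By Theorem \ref{th:hydro} with $N=2$ and Remark \ref{rem:random}, the empirical density converges weakly in probability to $u_x$, for every initial density with values in $[0,K]$. The Hamiltonians are the fluxes on the two sides, and $F$ is the current through the defect. The choice $N=1$ gives open boundaries with arbitrary order preserving reservoirs.

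Fluxes with several humps already occur for $K=2$. Take $c'=0$, $c(1,0)=c(2,1)=1$, $c(2,0)=2$ and $c(1,1)=\delta\le1$. The product measures with weights $(1,\zeta,\delta\zeta^2/2)$ are invariant \cite{Coc}. As $\delta\to0$, the flux tends to $1/4$ at the densities $1/2$ and $3/2$, and to $0$ at the density $1$. For such fluxes, relaxed conditions are described by several limiters \cite[Appendix A.3]{FM}, and Theorem \ref{th:real} shows that the whole family is needed.

\paragraph{Deposition and evaporation.}
Let $v\ge0$ be integer valued, and let $\Gamma$ be the set of $h:\Z^{d+1}\to\Z$ with $h(z)-h(w)\le v(z-w)$ for $|z-w|\le r$. Each height moves by $\pm1$ at rate $\lambda^\pm$, unless the result leaves $\Gamma$. These are the models of \cite{Rez2} with local constraints, and they satisfy \eqref{eq:U} on $\Gamma$. Theorem \ref{th:bulk} gives their hydrodynamic limit, with a deterministic Hamiltonian, for all $\lambda^\pm$ and in all dimensions. Theorem \ref{th:hydro} allows different rates on the two sides of a hyperplane and in a layer around it.

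\paragraph{Organization of the paper.}
Section \ref{sec:mean} shows that the height is close to its mean, and that the mean is an approximate solution. Section \ref{sec:comp} is deterministic and compares approximate solutions. Theorems \ref{th:hydro} and \ref{th:bulk} are proved in Section \ref{sec:limit}, and Theorem \ref{th:real} in Section \ref{sec:real}.

\section{The mean evolution}\label{sec:mean}

This section contains the probabilistic estimates. In Subsection \ref{ss:conc} we show that $\bS_th:=\E S_th$ is almost a local monotone semigroup. In Subsection \ref{ss:ham} we define $H^\a$ and $F$, and in Subsection \ref{ss:cons} we rescale these estimates. We set
$$\gamma=0.51.$$
The constants in the first two subsections do not depend on the initial height.

\subsection{Finite speed of propagation and concentration}\label{ss:conc}

A \emph{chain} issued from $(t,z)$ is a sequence of rings $(t_1,z_1),\dots,(t_k,z_k)$ with
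$$t\ge t_1>\dots>t_k>0,\qquad|z_1-z|\le r,\qquad|z_{i+1}-z_i|\le2r .$$
The mean number of chains with $k$ rings is at most $(Ct)^k/k!$. Hence, almost surely, only finitely many rings belong to such chains. Applying their updates in chronological order defines $S_th(z)$. Taking for $k$ a large multiple of $1+t$, we find $M_0\ge1$ such that
\begin{equation}\label{eq:cone}
\mbox{with probability at least $1-e^{-t}$, these updates involve only sites of $B(z,M_0(1+t))$.}
\end{equation}
By \eqref{eq:U}, the inequality $h\le g+c$ implies $S_th\le S_tg+\lceil c\rceil$. On the event \eqref{eq:cone}, the conclusion at $z$ only requires the inequality on that ball.

\begin{Lemma}[Properties of the mean evolution]\label{lem:mean}
For all heights $h,g$, all sites $z$ and all $s,t\ge0$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item $|\bS_th-\bS_sh|\le C|t-s|$.
\item If $h\le g+c$ on $B(z,M_0(1+t))$, then $\bS_th(z)\le\bS_tg(z)+c+C$.
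\item For all $k,K\ge1$,
$$\Big\|\sup_{s\le t,\ |w-z|\le K(1+t)}|S_sh(w)-\bS_sh(w)|\Big\|_{L^k}\le C_{k,K}(1+t)^\gamma .$$
\item $|\bS_{t+s}h-\bS_s(\bS_th)|\le C(1+t+s)^\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The number $\mathcal N$ of rings that can modify a given site during a time interval is a Poisson variable, with mean at most $C$ times its length. This gives (i). In (ii), the difference $S_th(z)-S_tg(z)$ is at most $c+1$ on the event \eqref{eq:cone}, and at most $c+2c_0\mathcal N$ in any case. The Cauchy-Schwarz inequality concludes.

We turn to (iii). Cut $[0,t]$ into $\lceil t\rceil$ intervals $[t_i,t_{i+1}]$ of length at most $1$, and let $\mathcal F_i$ be generated by the rings and updates up to time $t_i$. By the Markov property, the martingale $X_i=\E[S_th(z)\,|\,\mathcal F_i]$ is given by $X_i=\bS_{t-t_i}(S_{t_i}h)(z)$. The variable $X_i'=\bS_{t-t_{i+1}}(S_{t_i}h)(z)$ is $\mathcal F_i$-measurable, and (ii) gives
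$$|X_{i+1}-X_i'|\le c_0Y_i+C .$$
Here $Y_i$ is the maximum, over the sites of $B(z,M_0(1+t))$, of the number of rings that can modify the site during $(t_i,t_{i+1}]$. It is a maximum of at most $C(1+t)^{d+1}$ Poisson variables with bounded means, so $\|Y_i\|_{L^k}\le C_k\log(2+t)$. Since
$$X_{i+1}-X_i=(X_{i+1}-X_i')-\E[X_{i+1}-X_i'\,|\,\mathcal F_i],$$
the increments of the martingale satisfy the same bound. The inequalities of Burkholder and Minkowski then give, for $k\ge2$,
$$\|S_th(z)-\bS_th(z)\|_{L^k}\le C_k(1+t)^{1/2}\log(2+t).$$
Taking the maximum over integer times $s\le t$ and over the sites $w$ costs a factor $C_K(1+t)^{(d+2)/k}$. This is harmless for large $k$, and we may always increase $k$. Between integer times, the variation is again controlled by a maximum of Poisson variables. This proves (iii).

Finally, $\bS_{t+s}h=\E\,\bS_s(S_th)$. By (ii), the left-hand side of (iv) at $z$ is at most $C$ plus the expectation of the maximum of $|S_th-\bS_th|$ on $B(z,M_0(1+s))$. We conclude by (iii).
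\end{proof}

\subsection{The Hamiltonians and the junction function}\label{ss:ham}

Let $S^\a_t$ be the homogeneous model on $\Z^{d+1}$ built from $\mu^\a$. Lemma \ref{lem:mean} applies to it. For $p\in\R^{d+1}$, we write $l_p(z)=p\cdot z$.

\begin{Lemma}[Growth of a plane]\label{lem:H}
There is a bounded $M_0$-Lipschitz function $H^\a$ such that, for all $t$, $z$ and $p$,
$$|\bS^\a_tl_p(z)-p\cdot z+tH^\a(p)|\le C(1+t)^\gamma .$$
\end{Lemma}

\begin{proof}
Set $A_t=\bS^\a_tl_p(0)$. Translation invariance gives $|\bS^\a_tl_p-l_p-A_t|\le1$. By Lemma \ref{lem:mean} (iv),
$$|A_{t+s}-A_t-A_s|\le C(1+t+s)^\gamma .$$
Since $\gamma<1$, the limit $\bar A_t=\lim_j2^{-j}A_{2^jt}$ exists, and $|\bar A_t-A_t|\le C(1+t)^\gamma$. This limit is additive in $t$ and bounded by $Ct$, so it has the form $-tH^\a(p)$ with $|H^\a(p)|\le C$. Finally, $l_p\le l_q+M_0(1+t)|p-q|$ on $B(0,M_0(1+t))$, and the Lipschitz bound follows from Lemma \ref{lem:mean} (ii).
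\end{proof}

At the junction we simply define
\begin{equation}\label{eq:F}
F(p)=\limsup_{t\to\infty}\ -\frac{\bS_tW_p(0)}t .
\end{equation}
As above, $F$ is $M_0$-Lipschitz. It is nonincreasing in each $p^\a$, by monotonicity. We will only learn in Section \ref{sec:limit} that \eqref{eq:F} is a limit when $W_p$ is confined.

\subsection{Consistency of the rescaled mean}\label{ss:cons}

From now on, $M=2M_0+r+d+1$. A function of $(t,z)$ is called $L$-Lipschitz if it is so for the distance $|t-s|+|z-w|$.

\begin{Definition}[Solutions at a finite scale]
Let $H$ be $M$-Lipschitz, let $I$ be a compact interval, and let $O\subset\R^{d+1}$ be closed and convex. A continuous function $u$ is a \emph{$(\tau,\kappa)$-subsolution} in $I\times O$ if
\begin{equation}\label{eq:B}
u(t,z)\le\max_{|w|\le M\tau}\{u(t-\tau,z+w)-p\cdot w\}-\tau H(p)+\kappa\quad\mbox{for all }p\in\R^{d+1},
\end{equation}
whenever $t-\tau,t\in I$ and $B(z,M\tau)$ lies in the interior of $O$. A \emph{$(\tau,\kappa)$-supersolution} satisfies the reverse inequality, with $\min$ and $-\kappa$ in place of $\max$ and $\kappa$.
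\end{Definition}

A Lipschitz viscosity subsolution of $u_t+H(Du)=0$ is a $(\tau,0)$-subsolution for every $\tau>0$, and likewise for supersolutions. This is the classical comparison principle in cones of dependence \cite{CL1}, applied with an affine solution. Conversely, a function that is a $(\tau,0)$-subsolution for all $\tau>0$ is a viscosity subsolution, by Taylor expansion of the test function.

Let $u_0$ be confined, and set $\bar u^\e=\E u^\e$. By Lemma \ref{lem:mean} (i), these functions are $L$-Lipschitz on $[0,\infty)\times\e\JJ$, for some $L\ge1$ independent of $\e$. We extend them to $L$-Lipschitz functions on $[0,\infty)\times J$. Then $|\bar u^\e(0,\cdot)-u_0|\le C\e$.

\begin{Proposition}[Consistency]\label{pro:cons}
Let $T\ge1$ and $\e\le\tau\le T$.
\begin{enumerate}[label=(\roman*)]
\item On $[0,T]\times\R^d\times J_\a$, the function $\bar u^\e$ is a $(\tau,C\e^{1-\gamma})$-subsolution and supersolution for $H^\a$.
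\item For $\tau\le t\le T$, $\bar y\in\R^d$ and $p\in\R^{d+N}$,
\begin{equation}\label{eq:J}
\bar u^\e(t,\bar y,0)\le\max_{|(y,x)|\le M\tau}\{\bar u^\e(t-\tau,\bar y+y,x)-W_p(y,x)\}+\e\bS_{\tau/\e}W_p(0)+C(1+|p|)\e^{1-\gamma}.
\end{equation}
The reverse inequality holds with $\min$ in place of $\max$ and with the opposite error term.
\end{enumerate}
The constant $C$ depends only on the model, $L$ and $T$.
\end{Proposition}

\begin{proof}
We begin with (ii). Moving $\bar y$ to a nearest point of $\e\Z^d$ costs $C(1+|p|)\e$. By the choice of $M$, the ball of radius $\e M_0(1+\tau/\e)$ around the new point lies in $B((\bar y,0),M\tau)$. By Lemma \ref{lem:mean} (iv),
$$\bS_{t/\e}h^\e=\bS_{\tau/\e}\big(\bS_{(t-\tau)/\e}h^\e\big)+O(\e^{-\gamma}).$$
On the smaller ball, $\bS_{(t-\tau)/\e}h^\e$ lies below a translate of $W_p$, whose height is given by the maximum in \eqref{eq:J}. We apply Lemma \ref{lem:mean} (ii), use the invariance in $y$, and multiply by $\e$. The reverse inequality is obtained in the same way.

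For (i), inequality \eqref{eq:B} is trivial when $|p|$ exceeds a constant, since $\bar u^\e$ is $L$-Lipschitz and $H^\a$ is bounded. For the other $p$ we argue as above, with $l_p$ in place of $W_p$. Now the smaller ball only contains sites of the branch $\a$ with $x>r$. On the event \eqref{eq:cone}, the evolution therefore coincides with $S^\a$. As in Lemma \ref{lem:mean} (ii), the complementary event contributes $O(1)$ to the mean. We conclude with Lemma \ref{lem:H}.
\end{proof}

\section{Comparison at a finite scale}\label{sec:comp}

In this section the functions $H^\a$ and $F$ are only assumed to be $M$-Lipschitz. Subsection \ref{ss:one} deals with a single branch. Subsection \ref{ss:wedge} contains the main lemma, which makes no assumption at the junction. In Subsection \ref{ss:uniq} we deduce uniqueness for \eqref{eq:HJ}.

\subsection{Comparison on one branch}\label{ss:one}

The next lemma is a variant of the error estimate of Crandall and Lions \cite{CL2}. For $I=[t_0,t_1]$, we write $\partial_p=(\{t_0\}\times O)\cup(I\times\partial O)$.

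\begin{Lemma}[Maximum principle with an error]\label{lem:branch}
Let $u$ be a $(\tau,\kappa)$-subsolution and $v$ a $(\tau,\kappa)$-supersolution in $I\times O$. Assume that both are $L$-Lipschitz and that $u-v$ is bounded above. If $0<\eta\le1$ and $\kappa\le\eta\tau/4$, then
$$\sup_{I\times O}(u-v-\eta t)\le\sup_{\partial_p}(u-v-\eta t)+C\frac\tau\eta,\qquad C=C(L,M).$$
\end{Lemma}

\begin{proof}
Let $\delta=8M^2\tau/\eta$, and define on $I\times O\times O$
$$\Psi(t,z,z')=u(t,z)-v(t,z')-\frac{|z-z'|^2}{2\delta}-\eta t .$$
By the Lipschitz bounds, $\Psi(t,z,z')$ exceeds the value of $u-v-\eta t$ at $(t,z)$ by at most $L^2\delta/2$, and the same holds at $(t,z')$. Choose a point where $\Psi>\sup\Psi-\eta\tau/4$.

Suppose that \eqref{eq:B} is available at $(t,z)$ and its reverse at $(t,z')$. We use them with $p=(z-z')/\delta$, and call $w$ and $w'$ the points where the maximum and the minimum are attained. Subtracting, we get
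$$\Psi(t-\tau,z+w,z'+w')\ge\Psi(t,z,z')+\eta\tau-2\kappa-\frac{2M^2\tau^2}\delta\ge\Psi(t,z,z')+\frac{\eta\tau}4 .$$
This is impossible. Hence $(t,z)$ or $(t,z')$ lies within distance $M\tau$ of $\partial_p$, and the Lipschitz bounds give the result.
\end{proof}

\subsection{Inserting a wedge}\label{ss:wedge}

\begin{Lemma}[A common wedge]\label{lem:wedge}
Given $L,T\ge1$, there exist $C_*,C,\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$. Let $u,v$ be $L$-Lipschitz on $[0,T]\times J$. Assume that on each branch $u$ is an $(\eta^{10},\eta^{12})$-subsolution and $v$ is an $(\eta^{10},\eta^{12})$-supersolution for $H^\a$, and that
$$u(0,\cdot)\le v(0,\cdot)+\eta,\qquad\sup(u-v)>C_*\eta .$$
Then there exist points $(\bar t,\bar y)$ and $(\bar s,\bar w)$ in $[\eta,T]\times\R^d$, a number $\lambda$ and a slope $p$, with $|\lambda|+|p|\le C$ and
\begin{equation}\label{eq:level}
H^\a(p',p^\a)=\lambda\quad\mbox{for all }\a,
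\end{equation}
such that, for $-\eta^7\le t\le0$ and $|(y,x)|\le M\eta^7$,
\begin{equation}\label{eq:sandwich}
\left\{\begin{array}{l}
u(\bar t+t,\bar y+y,x)-u(\bar t,\bar y,0)\le W_p(y,x)-(\lambda-\frac\eta2)t+C\eta^9,\\[1mm]
v(\bar s+t,\bar w+y,x)-v(\bar s,\bar w,0)\ge W_p(y,x)-(\lambda+\frac\eta2)t-C\eta^9 .
\end{array}\right.
\end{equation}
\end{Lemma}

\begin{proof}
The constants depend only on $L$, $M$ and $T$, and $\eta$ is taken small with respect to them.

\medskip\noindent{\bf Step 1: the maximum is almost attained at the junction.}
We double the variables $t$ and $y$, but not $x$:
$$\Psi(t,y,s,w,x)=u(t,y,x)-v(s,w,x)-\eta t-\frac{|t-s|^2+|y-w|^2}{2\eta}.$$
Let $\Theta$ be the supremum of $\Psi$, and $\Theta_0$ its supremum on $\{x=0\}$. The Lipschitz bounds give
\begin{equation}\label{eq:init}
\Psi\le C_1\eta\quad\mbox{if }\min(t,s)\le\eta,\qquad\mbox{where }C_1=(1+L)^2 .
\end{equation}
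For each fixed value of $(t-s,y-w)$, we apply Lemma \ref{lem:branch} on each branch to $u$ and the corresponding translate of $v$. This yields
$$\Theta\le\max(C_1\eta,\Theta_0)+C\eta^9 .$$
We take $C_*=C_1+T+2$, so that $\Theta>(C_1+2)\eta$. Then $\Theta\le\Theta_0+C\eta^9$. Choose a point with $\Psi(\bar t,\bar y,\bar s,\bar w,0)>\Theta_0-\eta^9$. By \eqref{eq:init}, we have $\bar t,\bar s>\eta$. Replacing $\bar s$ by $\bar t$, or $\bar w$ by $\bar y$, increases $\Psi$ by less than $\eta^9$. Hence $|\bar t-\bar s|$ and $|\bar y-\bar w|$ are at most $(2L+1)\eta$. We set
$$p'=\frac{\bar y-\bar w}\eta,\qquad\lambda=-\frac{\bar t-\bar s}\eta-\frac\eta2 .$$

\medskip\noindent{\bf Step 2: normalization.}
We define
\begin{align*}
\hat u(t,y,x)&=u(\bar t+t,\bar y+y,x)-u(\bar t,\bar y,0)+(\lambda-\tfrac\eta2)t-p'\cdot y,\\
\hat v(s,w,x)&=v(\bar s+s,\bar w+w,x)-v(\bar s,\bar w,0)+(\lambda+\tfrac\eta2)s-p'\cdot w,
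\end{align*}
and we introduce the parameters
$$\nu=\frac\eta{4M},\qquad\beta=\frac\eta{8(1+M)},\qquad x_0=\frac{(2L+4)M\eta^7}\nu,\qquad\varrho=\frac{2(2L+3)x_0}\beta .$$
Thus $x_0$ is of order $\eta^6$ and $\varrho$ is of order $\eta^5$. Let $Z=\{(t,y):-\varrho\le t\le0,\ |y|\le\varrho\}$. Everywhere, $\Psi$ exceeds its value at the chosen point by at most $C\eta^9$. We expand the quadratic term, whose remainder on $Z\times Z$ is at most $3\varrho^2/\eta\le C\eta^9$. This gives, for some $e\le C\eta^9$,
\begin{equation}\label{eq:sep}
\hat u(t,y,x)\le\hat v(s,w,x)+e\quad\mbox{for all }(t,y),(s,w)\in Z\mbox{ and all }x .
\end{equation}
Since $\hat u$ and $\hat v$ vanish at the origin, we deduce
\begin{equation}\label{eq:lip}
\hat u\le e+Lx,\qquad\hat v\ge-e-Lx\qquad\mbox{for }(t,y)\in Z .
\end{equation}
We now fix a branch $\a$ and look for $p^\a$. Define $q_0$ by $q_0x_0=\max_Z\hat u(\cdot,\cdot,x_0)$. Then $-L\le q_0\le L+1$, and \eqref{eq:sep} gives $\hat v(\cdot,\cdot,x_0)\ge q_0x_0-e$ on $Z$.

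\medskip\noindent{\bf Step 3: barriers.}
Let $\varphi:[0,x_0]\to\R$ satisfy $\varphi(0)=0$ and have its slopes in an interval $\Lambda\subset[-L-3,L+3]$. We claim that the following holds on $\frac12Z\times[0,x_0]$.
\begin{enumerate}[label=(\alph*)]
\item If $\varphi$ is convex, $\varphi(x_0)\ge q_0x_0$ and $H^\a(p',\cdot)\ge\lambda-\eta/4$ on $\Lambda$, then $\hat u\le\varphi+C\eta^9$.
\item If $\varphi$ is concave, $\varphi(x_0)\le q_0x_0$ and $H^\a(p',\cdot)\le\lambda+\eta/4$ on $\Lambda$, then $\hat v\ge\varphi-C\eta^9$.
\end{enumerate}
For (a), consider the convex function
$$\psi(t,y,x)=-(\lambda-\tfrac\eta2)t+p'\cdot y+\varphi(x)+\beta(|y|-\tfrac\varrho2)_++\beta(-t-\tfrac\varrho2)_+ .$$
Each of its subgradients satisfies
$$\psi_t+H^\a(D\psi)\ge\frac\eta4-(1+M)\beta=\frac\eta8 .$$
So $\psi-\eta t/8$ is a viscosity supersolution. Let $\tilde u=u(\bar t+\cdot,\bar y+\cdot,\cdot)-u(\bar t,\bar y,0)$. On the parabolic boundary of $Z\times[0,x_0]$, we have $\tilde u-\psi\le e$. Indeed, this follows from \eqref{eq:lip} when $x=0$, and from the definition of $q_0$ when $x=x_0$. When $|y|=\varrho$ or $t=-\varrho$, it follows from \eqref{eq:lip} and $\beta\varrho/2=(2L+3)x_0$. Lemma \ref{lem:branch}, with $\eta/8$ in place of $\eta$, now gives $\tilde u-\psi\le C\eta^9$, which is (a).

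The proof of (b) is the same, with the concave function
$$-(\lambda+\tfrac\eta2)t+p'\cdot y+\varphi(x)-\beta(|y|-\tfrac\varrho2)_+-\beta(-t-\tfrac\varrho2)_+ .$$

\medskip\noindent{\bf Step 4: choice of the slope.}
Assume first that $H^\a(p',q_0)\ge\lambda$. Let $q$ be the largest number in $[-L-2,q_0]$ with $H^\a(p',q)=\lambda$, and $q=-L-2$ if there is none. Then $H^\a(p',\cdot)\ge\lambda-\eta/4$ on $[q,q_0+\nu]$. So (a) applies to
$$\varphi(x)=\max\{qx,\ (q_0+\nu)x-\nu x_0\}.$$
Since $q_0+\nu-q\le2L+4$, we have $\varphi(x)=qx$ for $x\le M\eta^7$. Therefore
$$\hat u\le qx+C\eta^9\quad\mbox{on }\tfrac12Z\times[0,M\eta^7].$$
On the other hand, $\hat u(0,0,M\eta^7)\ge-LM\eta^7$. This forces $q>-L-2$, and so $H^\a(p',q)=\lambda$. We can then apply (b) to $\varphi(x)=qx$, and we get $\hat v\ge qx-C\eta^9$ on the same set.

If $H^\a(p',q_0)<\lambda$, let $q$ be the smallest number in $[q_0,L+2]$ with $H^\a(p',q)=\lambda$, and $q=L+2$ if there is none. We apply (b) to $\min\{qx,(q_0-\nu)x+\nu x_0\}$. As before this shows that $q<L+2$, and then (a) applies to $qx$.

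In both cases we set $p^\a=q$. Since $\varrho/2\ge M\eta^7$, we have proved \eqref{eq:level} and \eqref{eq:sandwich}.
\end{proof}

\subsection{Uniqueness for the junction problem}\label{ss:uniq}

\begin{Proposition}[Comparison of Lipschitz solutions]\label{pro:uniq}
Let $u$ be a strong subsolution and $v$ a strong supersolution of the first two lines of \eqref{eq:HJ}, both Lipschitz on $[0,T]\times J$. If $u(0,\cdot)\le v(0,\cdot)$, then $u\le v$.
\end{Proposition}

\begin{proof}
Otherwise Lemma \ref{lem:wedge} applies for all small $\eta$. Let $\tau=\eta^7$ and $\zeta>0$. For $-\tau\le t<0$ and $|z|\le\tau$, with $z=(y,x)$, consider
$$u(\bar t+t,\bar y+y,x)-u(\bar t,\bar y,0)-\psi(t,z),\qquad\psi=W_p(z)-\Big(\lambda-\frac\eta4\Big)t+\frac{\eta|z|^2}{16M\tau}+\frac\zeta{|t|}.$$
By \eqref{eq:sandwich}, this function is at most $C\eta^9-\eta^8/(16M)<-\eta^9$ when $t=-\tau$ or $|z|=\tau$. For small $\zeta$, it exceeds $-\eta^9$ at some point near the origin. So it has a maximum with $t>-\tau$ and $|z|<\tau$.

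At that point $\psi_t\ge-\lambda+\eta/4$, and $D\psi$ is within $\eta/(8M)$ of the gradient of $W_p$. If $x>0$, then \eqref{eq:level} gives $\psi_t+H^\a(D\psi)\ge\eta/8$, which is excluded. Hence $x=0$, and the junction inequality gives $F(p)\le\lambda-\eta/8$. The symmetric argument for $v$ gives $F(p)\ge\lambda+\eta/8$, a contradiction.
\end{proof}

\section{Proof of the hydrodynamic limit}\label{sec:limit}

We first prove the convergence by comparing two scales. We then identify the limit, and finally we study the Riemann problem.

\begin{proof}[Proof of Theorem \ref{th:hydro}]
We fix a confined $u_0$ and $T\ge1$.

\medskip\noindent{\bf Step 1: comparison of two scales.}
We claim that, for small $\e$ and for $\e_1,\e_2\in[\e/2,\e]$,
\begin{equation}\label{eq:cauchy}
\bar u^{\e_1}-\bar u^{\e_2}\le C_*\e^{1/25}\quad\mbox{on }[0,T]\times J .
\end{equation}
Set $\eta=\e^{1/25}$. For small $\e$, we have $\eta^{10}\ge\e$ and $\eta^{12}=\e^{0.48}\ge C\e^{1-\gamma}$. If \eqref{eq:cauchy} fails, Proposition \ref{pro:cons} (i) allows us to apply Lemma \ref{lem:wedge} to $u=\bar u^{\e_1}$ and $v=\bar u^{\e_2}$.

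We now let the wedge $W_p$ evolve for the microscopic time $s=\eta^7/\e$. It corresponds to the macroscopic times $\tau_i=\e_is\in[\eta^7/2,\eta^7]$. We insert the first line of \eqref{eq:sandwich} in \eqref{eq:J}, written for $\bar u^{\e_1}$ at $(\bar t,\bar y)$ with $\tau=\tau_1$. We insert the second line in the reverse inequality, written for $\bar u^{\e_2}$ at $(\bar s,\bar w)$ with $\tau=\tau_2$. We obtain
$$0\le\Big(\lambda-\frac\eta2\Big)\tau_1+\e_1\bS_sW_p(0)+C\eta^9,\qquad0\ge\Big(\lambda+\frac\eta2\Big)\tau_2+\e_2\bS_sW_p(0)-C\eta^9 .$$
Dividing by $\tau_1$ and $\tau_2$ gives
$$\frac\eta2-C\eta^2\le\lambda+\frac{\bS_sW_p(0)}s\le-\frac\eta2+C\eta^2 .$$
This is impossible for small $\eta$, and \eqref{eq:cauchy} follows.

Summing \eqref{eq:cauchy} along dyadic scales, we see that $\bar u^\e$ converges as $\e\to0$ to an $L$-Lipschitz function $u$, with
$$|\bar u^\e-u|\le C\e^{1/25}\quad\mbox{on }[0,T]\times J .$$
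Together with Lemma \ref{lem:mean} (iii), this gives \eqref{eq:rate}.

\medskip\noindent{\bf Step 2: identification of the limit.}
Clearly $u(0,\cdot)=u_0$. By Proposition \ref{pro:cons} (i), $u$ is a $(\tau,0)$-subsolution and supersolution on each branch for all $\tau>0$. So it is a viscosity solution away from the junction.

Next, fix $\tau$ and $p$, and let $\e\to0$ along a sequence for which the times $\tau/\e$ realize the upper limit in \eqref{eq:F}. Since the whole family $\bar u^\e$ converges, \eqref{eq:J} becomes
$$u(t,\bar y,0)\le\max_{|(y,x)|\le M\tau}\{u(t-\tau,\bar y+y,x)-W_p(y,x)\}-\tau F(p),$$
and the reverse inequality holds with the minimum. Suppose that a test function $\psi$ touches $u$ from above at $(t,\bar y,0)$. Taking $p=D\psi(t,\bar y,0)$, we get $0\le-\tau\psi_t-\tau F(p)+o(\tau)$, which is the subsolution inequality. The supersolution inequality is obtained in the same way. Thus $u$ solves \eqref{eq:HJ}, and it is the only Lipschitz solution by Proposition \ref{pro:uniq}. This proves (i) and (ii).

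\medskip\noindent{\bf Step 3: the Riemann problem.}
Let $u_0=W_p$ be confined. Then $h^\e=W_p$ for all $\e$, so $u$ is positively homogeneous of degree one and \eqref{eq:F} is a limit. By uniqueness, $u-p'\cdot y$ does not depend on $y$. Hence
$$u(t,y,0)=p'\cdot y-\lambda t,\qquad\mbox{where }\lambda=F(p).$$
The almost sure convergence follows from \eqref{eq:rate} with $\e=1/n$ and $k=50$, by the Borel-Cantelli lemma.

Fix $\a$ and write $H=H^\a(p',\cdot)$. The function $w(t,x)=u(t,0,x)$ solves $w_t+H(w_x)=0$ on the half line, with $w(0,x)=p^\a x$ and $w(t,0)=-\lambda t$. We compute its slope at $x=0$, using the classical comparison principle for this Dirichlet problem.

If $H(p^\a)=\lambda$, then $w=p^\a x-\lambda t$, and we set $\hat p^\a=p^\a$. Assume now that $H(p^\a)<\lambda$. Let $q>p^\a$ and $\delta>0$ be such that $H\le\lambda-\delta$ on $[p^\a,q]$. The concave function
$$\min\{qx,\ p^\a x+\delta t\}-\lambda t$$
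is a subsolution with the same initial and boundary values as $w$. So $w(1,x)\ge qx-\lambda$ for small $x$, and in particular $q\le L$. It follows that there is a smallest $\hat p^\a>p^\a$ with $H(\hat p^\a)=\lambda$. Comparison with the solution $\hat p^\a x-\lambda t$ gives the opposite bound, so $w_x(t,0)=\hat p^\a$. If $H(p^\a)>\lambda$, the symmetric argument shows that $w_x(t,0)$ is the largest $\hat p^\a<p^\a$ with $H(\hat p^\a)=\lambda$.

In all cases, $G^\a(\hat p^\a,p^\a)=H(\hat p^\a)=\lambda$. Finally, let $\mathbf 1=(1,\dots,1)$ and $\delta>0$. The functions $W_{(p',\hat p\pm\delta\mathbf 1)}-\lambda t$ touch $u$ from above and from below at $(1,0,0)$. Letting $\delta\to0$ in the junction inequalities gives $F(p',\hat p)=\lambda$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bulk}]
Let $u_0$ be $L_0$-Lipschitz. Translating $h^\e$ by a unit vector changes it by at most $L_0$. By translation invariance, the increments of $\bS_th^\e$ between neighbouring sites are then at most $L_0+1$. So $u_0$ is confined.

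Let $H$ be given by Lemma \ref{lem:H}. The proof of Proposition \ref{pro:cons} (i) now applies with $O=\R^{d+1}$. We use Lemma \ref{lem:branch} to compare $\bar u^\e$ and $u$ in both directions, with $\eta=\e^{1/7}$ and $\tau=\eta^2$. This is allowed for small $\e$, because $3/7<1-\gamma$. It gives $|\bar u^\e-u|\le C\e^{1/7}$ on $[0,T]\times\R^{d+1}$, and we conclude by Lemma \ref{lem:mean} (iii).
\end{proof}

\section{Realization of relaxed junction conditions}\label{sec:real}

We work in the setting of Subsection \ref{ss:which}. In Subsection \ref{ss:germ} we show that an element of $\mathcal R$ is determined by its stationary wedges. In Subsection \ref{ss:defect} we build a defect for which these wedges are almost stationary. All constants depend only on the dynamics on the branches.

\subsection{Relaxed conditions and their germs}\label{ss:germ}

The germ of $F\in\mathcal R$ is
$$\mathcal G(F)=\{q\in Q:\ F(q)=H^\a(q^\a)\mbox{ for all }\a\}.$$
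It contains the vectors $\hat p$ of \eqref{eq:relaxed}. A linear height of slope $a_\a$ or $b_\a$ cannot be changed on a finite set without breaking the constraints. It is therefore frozen, and $H^\a(a_\a)=H^\a(b_\a)=0$.

\begin{Lemma}[Properties of $\mathcal R$]\label{lem:R}
Let $F,F_1\in\mathcal R$ and $p,q\in Q$.
\begin{enumerate}[label=(\roman*)]
\item $|F(p)-F(q)|\le M\max_\a|p^\a-q^\a|$.
\item If $p^\a=a_\a$ for some $\a$, then $F(p)\ge0$. If $p^\a=b_\a$ for some $\a$, then $F(p)\le0$.
\item $\sup_Q|F_1-F|=\sup_{\mathcal G(F)}|F_1-F|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i), assume that $F(p)>F(q)$. Then $F(\hat p)>F(\hat q)$, so $\hat p^\a\le\hat q^\a$ for some $\a$. Hence
$$F(p)=G^\a(\hat p^\a,p^\a)\le G^\a(\hat q^\a,p^\a)\le F(q)+M|p^\a-q^\a| .$$
For (ii), if $p^\a=a_\a$, then $F(p)$ is the maximum of $H^\a$ on $[a_\a,\hat p^\a]$, which is at least $H^\a(a_\a)=0$. The other case is symmetric.

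For (iii), let $\hat p$ and $\hat p_1$ be associated with $p$ by $F$ and $F_1$. If $F_1(p)>F(p)$, then $G^\a(\hat p_1^\a,p^\a)>G^\a(\hat p^\a,p^\a)$, so $\hat p_1^\a>\hat p^\a$ for all $\a$. Therefore
$$0<F_1(p)-F(p)=F_1(\hat p_1)-F(\hat p)\le F_1(\hat p)-F(\hat p).$$
The case $F_1(p)<F(p)$ is symmetric.
\end{proof}

\subsection{Construction of the defect}\label{ss:defect}

\begin{proof}[Proof of Theorem \ref{th:real}]
The inclusion $\mathcal E\subset\mathcal R$ follows from Theorem \ref{th:hydro} (iii), since the slopes of the limit stay in $Q$. By Lemma \ref{lem:R} (i) and the compactness of $Q$, we can pass to the limit in \eqref{eq:relaxed}, so $\mathcal R$ is closed. We now fix $F\in\mathcal R$ and $\ell\ge r$.

\medskip\noindent{\bf Step 1: the rule at the junction.}
Adding identity updates if necessary, we may assume that $\omega\ge2\max_\a\sup|H^\a|$, so that $\omega\ge2\sup_Q|F|$. We keep the updates of the branches at all sites $x>r$, and we make no update at the sites $0<x\le r$. For $h\in\Gamma$, let $p(h)\in Q$ be the vector of average slopes
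$$p^\a(h)=\frac{h(\ell)-h(0)}\ell,\qquad\mbox{the site $\ell$ being taken in }J_\a .$$
When the clock at the origin rings, we draw $\sigma$ uniformly in $\{-1,1\}$ and $\theta$ uniformly in $[0,\omega/2]$. We set $k(h)=h(0)+\sigma$ if $\theta<-\sigma F(p(h))$, and $k(h)=h(0)$ otherwise. The update is
$$Uh(x)=\mbox{median}\,\{k(h)+a_\a x,\ h(x),\ k(h)+b_\a x\}\quad\mbox{for }x\in J_\a .$$
Then $Uh\in\Gamma$, $|Uh-h|\le1$ and $U(h+1)=Uh+1$. The height at the origin has drift $-F(p(h))$.

The update changes no site $x\ge\ell$. Indeed, if $k(h)=h(0)+1$, then $F(p(h))<0$. By Lemma \ref{lem:R} (ii), $p^\a(h)>a_\a$ for all $\a$, and so $h(x)\ge k(h)+a_\a x$ for $x\ge\ell$. The case $k(h)=h(0)-1$ is symmetric.

The update is also monotone. Let $h\le g$ on $B(0,\ell)$. If $h(0)<g(0)$, then $k(h)\le k(g)$ because both can only move in the direction $\sigma$, by one unit. If $h(0)=g(0)$, then $p(h)\le p(g)$, and $k(h)\le k(g)$ by the monotonicity of $F$. So we have defined a defect, which we extend to real heights by Remark \ref{rem:ext}. Let $F_\ell\in\mathcal R$ be its junction function.

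\medskip\noindent{\bf Step 2: estimates uniform in $\ell$.}
The proof of Lemma \ref{lem:mean} used three facts: the steps are bounded, each site is modified by clocks of bounded total rate, and \eqref{eq:cone} holds. The first two are uniform in $\ell$.

For the third, consider the chains made of rings away from the origin. With probability at least $1-e^{-t}$, those issued at time $t$ from $z$ or from one of the $N\ell+1$ sites of $B(0,\ell)$ have at most $C(\ell+t)$ rings. A ring at the origin only involves $B(0,\ell)$. It matters for $S_th(z)$ only if $z$, or an update in a chain issued from $z$, meets this ball. Hence \eqref{eq:cone} holds with the radius $C(\ell+t)$. Lemma \ref{lem:mean} therefore holds with $\ell+t$ in place of $1+t$, and with constants independent of $\ell$. In particular,
\begin{equation}\label{eq:double}
|\bS_{2t}h-\bS_t(\bS_th)|\le Ct^\gamma\quad\mbox{for }t\ge\ell .
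\end{equation}

\medskip\noindent{\bf Step 3: coupling with the homogeneous models.}
Fix $q\in\mathcal G(F)$ and set $\lambda=F(q)$. Let $h_t=S_t\lfloor W_q\rfloor$. Let $g^\a_t$ be the homogeneous model on $\Z$ of the branch $\a$, started from $\lfloor q^\a x\rfloor$. We couple it with $h_t$ by using the same rings and updates at the sites $x>r$ of $J_\a$. We claim that $D_t=h_t-g^\a_t$ satisfies
\begin{equation}\label{eq:coupling}
|D_t(x)|\le\sup_{s\le t}|D_s(0)|+2r(b_\a-a_\a)\quad\mbox{for all }x\in J_\a .
\end{equation}
For $x\le2r$, this follows from the bounds on the increments. We check that each ring preserves it. A common update does so by \eqref{eq:U}, the right-hand side being an integer. An update of $g^\a$ alone only changes sites $x\le2r$. If the update at the junction raises $h(x)$, the new value is $h_t(0)+a_\a x$, while $g^\a_t(x)\ge g^\a_t(0)+a_\a x$. So $D(x)$ increases, to a value at most $D_t(0)$. Likewise, if it lowers $h(x)$, then $D(x)$ decreases to a value at least $D_t(0)$. Since each value depends on finitely many rings, \eqref{eq:coupling} follows by induction.

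\medskip\noindent{\bf Step 4: the wedge is almost stationary up to time $\ell$.}
We set
$$X_t=h_t(0)+\lambda t,\qquad X^*_t=\sup_{s\le t}|X_s|,\qquad\delta=\max_\a\ \sup_{s\le\ell,\ x\in\{0,\ell\}}|g^\a_s(x)-q^\a x+\lambda s| .$$
Since $H^\a(q^\a)=\lambda$, Lemmas \ref{lem:mean} (iii) and \ref{lem:H} give $\E\delta\le C\ell^\gamma$. By \eqref{eq:coupling},
$$|p^\a(h_t)-q^\a|\le\frac{2X^*_t+2\delta+C}\ell\quad\mbox{for }t\le\ell .$$
On the other hand,
$$X_t=\int_0^t\big(F(q)-F(p(h_s))\big)\,ds+\mathcal M_t,$$
where $\mathcal M$ is a martingale with unit jumps occurring at a bounded rate. By Doob's inequality, $\E\sup_{t\le\ell}|\mathcal M_t|\le C\sqrt\ell$. Lemma \ref{lem:R} (i) and Gronwall's lemma now give
$$X^*_\ell\le C\Big(1+\delta+\sup_{t\le\ell}|\mathcal M_t|\Big),\qquad\mbox{hence}\quad\E X^*_\ell\le C\ell^\gamma .$$
We use \eqref{eq:coupling} once more, together with Lemma \ref{lem:H}. Setting $\Delta(t)=\sup_\JJ|\bS_tW_q-W_q+\lambda t|$, we obtain $\Delta(\ell)\le C\ell^\gamma$.

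\medskip\noindent{\bf Step 5: conclusion.}
By \eqref{eq:double} and monotonicity, $\Delta(2t)\le2\Delta(t)+Ct^\gamma$ for $t\ge\ell$. Since $\gamma<1$, it follows that
$$\frac{\Delta(2^j\ell)}{2^j\ell}\le C\ell^{\gamma-1}\quad\mbox{for all }j\ge0 .$$
The wedge $W_q$ is confined, so \eqref{eq:F} is a limit, and $|F_\ell(q)-F(q)|\le C\ell^{\gamma-1}$. This holds for every $q\in\mathcal G(F)$, with the same constant. Lemma \ref{lem:R} (iii) extends the bound to $Q$, and the theorem is proved.
\end{proof}

\end{document}
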